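\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the Broadcast and Evaluation Complexity\\ of Nonsmooth Convex Finite-Sum Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimizing the average of $n$ convex Lipschitz functions on a convex body in $\R^d$, where each function is held by a different agent. At high accuracy, the best known general methods spend $\tO(nd^2)$ bits of broadcast communication, or $\tO(nd^2)$ evaluations of individual functions. We reduce both bounds to $\tO(nd+d^2)$. The tool is a variance-reduced cutting-plane method that converges linearly without smoothness or strong convexity, using $\tO(n+d)$ individual subgradients and $\tO(nd)$ individual function values. For $n\ge d$ and every accuracy $\epsilon\le1/20$, it follows that the broadcast complexity and the evaluation complexity are both $d\min\{n,\epsilon^{-2}\}$ up to logarithmic factors. This answers a question of Alistarh and Korhonen in that range. The same method exactly minimizes a sum of $n$ submodular functions on $d$ elements, with integer values bounded by $M$, using $O((nd+d^2)\log^3(2nM))$ evaluations.
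\end{abstract}

\section{Introduction}

The subject of this paper is the problem
\begin{align}\label{prob}
\min_{x\in\X} f(x)=\frac1n\sum_{i=1}^n f_i(x),
\end{align}
where $\X\subset\R^d$ is a convex body and each $f_i$ is convex and Lipschitz, but possibly nonsmooth. Stochastic gradient descent finds an $\epsilon$-suboptimal solution with $O(\epsilon^{-2})$ individual subgradients, and $\tO(n+\sqrt n/\epsilon)$ individual proximal steps also suffice \cite{WS16}. For small $\epsilon$ one turns to cutting-plane methods \cite{Levin,Newman,LSW}. They take $\tO(d)$ iterations, each of which collects a subgradient from all $n$ functions. Writing down these subgradients takes $\tO(nd^2)$ bits. If only function values are available, the corresponding cost is $\tO(nd^2)$ evaluations \cite{Protasov,LSV}.

The number of bits matters when the functions belong to different agents. Tsitsiklis and Luo \cite{TL} introduced this question and gave a protocol with $\tO(d^2)$ bits for two agents. Alistarh and Korhonen \cite{AK} proved a lower bound of order $nd$ for point-to-point messages. They left open the complexity of optimization in the \emph{broadcast} (or blackboard) model, in which all agents see every message. Efficient protocols are known for regression and linear programming \cite{VWW,GLPSWY}. For general convex sums, Dong et al.\ \cite{DJLPY} showed that $\tO(\sum_id_i)$ subgradients suffice when $f_i$ depends on $d_i$ coordinates, and Ghadiri et al.\ \cite{GLPSWY} obtained $\tO(\sum_id_i^2)$ broadcast bits. When the functions depend on all coordinates, this is again $\tO(nd^2)$. We know of no better bound with polylogarithmic dependence on $1/\epsilon$.

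For smooth problems, variance reduction \cite{SVRG,PAGE} removes the need to involve every function in every iteration. Bai, Liu and Luo \cite{BLL} apply it at the level of agents. In their method DRONE, each agent stores a local estimate, a typical iteration takes corrections from a few sampled agents, and all agents are refreshed only occasionally. Under the Polyak--{\L}ojasiewicz condition this gives a nearly optimal linear rate. Smoothness is essential to their analysis, since it makes the corrections small when the iterates are close. Subgradients of a nonsmooth function can differ by a constant at arbitrarily close points.

We show that this scheme of stored estimates, sampled agents and rare refreshes works for every convex sum. Each agent stores an affine lower bound on its function. The corrections are then nonnegative, and nonnegativity takes over the role of smoothness. Our results are the following.
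\begin{itemize}
\item We give a method that solves Problem~\eqref{prob} with $\tO(n+d)$ individual subgradients, $\tO(nd)$ individual values and $\tO(nd+d^2)$ broadcast bits. This saves a factor of order $\min\{n,d\}$. In particular, $d$ agents can match the bound of Tsitsiklis and Luo for two agents, up to logarithms.
\item We solve the problem with $\tO(nd+d^2)$ evaluations and no subgradients. The same bound holds for exact minimization of a sum of submodular functions.
\item For $n\ge d$, we conclude that the broadcast and evaluation complexities of Problem~\eqref{prob} are both $\tilde\Theta(d\min\{n,\epsilon^{-2}\})$.
\end{itemize}
Tables~\ref{tab:bits} and~\ref{tab:values} place these bounds beside earlier ones. We count bits and oracle calls, and we do not bound local computation. For $n<d$ our upper bounds still hold, but we do not prove that the term $d^2$ is necessary.

\begin{table}[t]
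\centering
\caption{The cost of solving Problem~\eqref{prob} to high accuracy in the broadcast model.}\label{tab:bits}
\vskip0.2cm
\begin{tabular}{lccl}
\toprule
Algorithm & Subgradients & Bits & Reference\\
\midrule
Cutting planes on the sum & $\tO(nd)$ & $\tO(nd^2)$ & \cite{Levin,Newman,TL}\\
Decomposable cutting planes & $\tO(nd)$ & $\tO(nd^2)$ & \cite{DJLPY,GLPSWY}\\
VR-CUT & $\tO(n+d)$ & $\tO(nd+d^2)$ & Theorem~\ref{thm:bits}\\
\midrule
Lower bound & & $\Omega(nd)$ & Theorem~\ref{thm:lower}\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[t]
\centering
\caption{The number of individual function evaluations when no subgradients are available.}\label{tab:values}
\vskip0.2cm
\begin{tabular}{lccc}
\toprule
Summands & Earlier bound & VR-CUT & Lower bound\\
\midrule
Convex, high accuracy & $\tO(nd^2)$ \cite{Protasov,LSV} & $\tO(nd+d^2)$ & $\Omega(nd)$\\
Submodular, exact & $\tO(nd^2)$ \cite{LSW} & $\tO(nd+d^2)$ & $\tilde\Omega(nd)$\\
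\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}

This section fixes the problem class and the cost measures.

\subsection{Notation and Assumptions}

We write $\|\cdot\|$ for the Euclidean norm, $a_+=\max\{a,0\}$, and $\one_S$ for the indicator vector of $S\subseteq[d]$. We put $F=\sum_{i=1}^nf_i$ and let $x^*$ be a minimizer of $F$ on $\X$. A tilde hides powers of $\log(nd/\epsilon)$, or of $\log(ndM)$ in the submodular case.

\begin{assumption}\label{asm}
The set $\X$ is a known compact convex subset of the unit ball with nonempty interior. Each $f_i:\R^d\to\R$ is convex and $1$-Lipschitz.
\end{assumption}

Other radii and Lipschitz constants reduce to this case by rescaling $\epsilon$.

\begin{definition}
A point $\hat x\in\X$ is \emph{$\epsilon$-suboptimal} if $f(\hat x)\le f(x^*)+\epsilon$. An algorithm \emph{solves} a problem if, on every instance, its output is correct with probability at least $2/3$.
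\end{definition}

\subsection{Oracles and Broadcast Protocols}

\begin{definition}
An \emph{evaluation} takes $i\in[n]$ and $x\in\R^d$ and returns $f_i(x)$. A call to the \emph{incremental first-order oracle} (IFO) takes $i\in[n]$ and $x\in\X$ and returns $f_i(x)$ together with a subgradient of $f_i$ at $x$.
\end{definition}

\begin{definition}
In a \emph{broadcast protocol}, agent $i$ knows $f_i$ and all agents share a random seed. At each step one agent, determined by the seed and the transcript, posts a bit that everyone sees. The output is a function of the seed and the final transcript. The cost is the largest possible number of posted bits.
\end{definition}

In the \emph{submodular problem}, each $f_i:2^{[d]}\to\mathbb Z\cap[-M,M]$ is submodular with $f_i(\emptyset)=0$, where $M\ge1$. An evaluation returns one number $f_i(S)$, and the goal is a set that minimizes $\sum_if_i(S)$.

\section{The Lower Bounds}\label{sec:lower}

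We begin with the benchmarks for our algorithm. Both results in this section are variants of known arguments, and we include their proofs for completeness. The first uses linear functions, for which optimization amounts to estimating a mean. It is in the spirit of the bounds of Braverman et al.\ \cite{BGMNW} for distributed mean estimation.

\begin{theorem}\label{thm:lower}
Let $\X$ be the unit ball and let $0<\epsilon\le1/20$.
\begin{enumerate}
\item[(a)] Every broadcast protocol that solves Problem~\eqref{prob} costs $\Omega(d\min\{n,\epsilon^{-2}\})$ bits.
\item[(b)] Every algorithm that solves it from evaluations alone makes $\Omega(d\min\{n,\epsilon^{-2}\})$ evaluations in expectation on some instance.
\item[(c)] Every algorithm that solves the submodular problem with $M\ge d$ makes $\Omega(nd/\log(2d))$ evaluations in the worst case.
\end{enumerate}
\end{theorem}

By analogy with the smooth case, one might hope for $\tO(n+d)$ oracle calls in total. This is impossible. To see why, we distribute the links of a zero-chain among the agents, as in \cite{BLL}, and hide their owners. The construction is the one that Carmon et al.\ \cite{CJJS} used for a maximum of losses, and the exponent $1/3$ goes back to Nemirovski \cite{Nem94}.

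\begin{proposition}\label{prop:ifo}
Let $\X$ be the unit ball, and let $m$ be an integer with $16\le m\le n/2$ and $d\ge1000m^3\ln n$. Solving Problem~\eqref{prob} with $\epsilon\le1/(4n\sqrt m)$ requires more than $nm/16$ IFO calls in the worst case.
\end{proposition}

For $n\ge d$, the average agent must therefore be consulted $\tilde\Omega(d^{1/3})$ times. Our method consults every agent often, but it almost always asks for a single number.

\section{A Variance-Reduced Cutting-Plane Algorithm}\label{sec:alg}

In this section $\X$ may be any convex body in $\R^d$. We assume only that the $f_i$ are continuous and convex on $\X$, with $|f_i|\le B$ for some $B\ge1$. Fix a tolerance $\gamma\in(0,1]$.

The algorithm bisects on a level $U$ and looks for a point with $F\le U+\gamma$. It stores affine functions $\ell_i$ with $-B\le\ell_i\le f_i$ on $\X$, and it works with the affine function
\[
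\Gamma(x)=U-\sum_{i=1}^n\ell_i(x).
\]
Suppose that $F(x^*)\le U-\gamma$. Then $\Gamma(x^*)\ge\gamma$ for every admissible choice of the $\ell_i$. We will show that an epoch of $\tO(d)$ iterations either finds a good point or shrinks $\Gamma(x^*)$ by a constant factor on average. The second outcome cannot occur many times.

The functions are accessed through two rules, which Section~\ref{sec:upper} implements in each model.

\begin{definition}\label{def:rules}
A \emph{cut rule} takes $i\in[n]$ and $x\in\X$ and returns an affine function $g_i$ with $-B\le g_i\le f_i$ on $\X$. A \emph{selection rule} takes $U$, the $\ell_i$, and a point $x\in\X$ with $\Gamma(x)>0$. It either \emph{succeeds}, by returning $z\in\X$ with $F(z)\le U+\gamma$, or returns an index. Both rules may use fresh randomness. Let $p_i$ be the probability that the selection rule returns $i$. We require that
\begin{align}\label{eq:compat}
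p_i\,\Gamma(x)\le g_i(x)-\ell_i(x)
\end{align}
for every $i$ with $p_i>0$ and every cut $g_i$ that can be returned at $(i,x)$.
\end{definition}

The basic example takes $g_i$ to be a tangent of $f_i$ at $x$. If $F(x)>U$, the nonnegative residuals $f_i(x)-\ell_i(x)$ add up to more than $\Gamma(x)$. Sampling an agent in proportion to its residual then satisfies \eqref{eq:compat}.

We measure residuals relative to $\Gamma$, using a projective change of variables \cite{CC}. Let
\begin{align}\label{eq:proj}
\X'=\{x\in\X:\Gamma(x)\ge\gamma/2\},\qquad P(x)=\frac{(x,1)}{\Gamma(x)}\in\R^{d+1},\qquad \Y=P(\X').
\end{align}
For an affine function $r(x)=\ip cx+c_0$, define the linear function $\hat r(y)=\ip{(c,c_0)}{y}$. Then
\[
\hat r(P(x))=r(x)/\Gamma(x).
\]
The map $P$ is injective, and $\Y$ is the section of the convex cone generated by $\X'\times\{1\}$ by the hyperplane $\hat\Gamma=1$. If $\X'$ has nonempty interior, $\Y$ is therefore a compact convex set of dimension $d$.

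An epoch maintains a log-concave distribution $\mu_t$ on $\Y$ and queries the point $x_t$ that corresponds to its mean $y_t$. For an index with $p_i>0$ and a cut $g_i$ at $(i,x_t)$, we define
\begin{align}\label{eq:defs}
r_i=g_i-\ell_i,\qquad a_i(y)=\frac{\hat r_i(y)}{\hat r_i(y_t)},\qquad \theta_i=\frac{p_i}{\hat r_i(y_t)}.
\end{align}
Condition \eqref{eq:compat} gives $0<\theta_i\le1$. The function $a_i$ has mean $1$ under $\mu_t$, and $p_ia_i=\theta_i\hat r_i$. We call the cut \emph{flat} if the standard deviation of $a_i$ under $\mu_t$ is at most $288$, and \emph{steep} otherwise. With $\eta=10^{-6}$, the loss of the cut is
\begin{align}\label{eq:loss}
\phi_t=\begin{cases}\eta\,a_i,&\text{if the cut is flat},\\ \eta\,(a_i)_+/8,&\text{if the cut is steep}.\end{cases}
\end{align}
Flat cuts give linear losses, so their average can be added to the stored affine functions. A steep cut may be very negative at $x^*$, and it is never stored. However, it is large on a constant fraction of $\mu_t$, so a small multiple of its positive part already makes enough progress.

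Algorithms~\ref{alg:epoch} and~\ref{alg:main} give the full method, with the parameters
\begin{align}\label{eq:params}
\alpha=\frac{\gamma}{160nB},\qquad
T=\Big\lceil\frac{16d}{\eta}\ln\frac1\alpha\Big\rceil,\qquad
J=\Big\lceil\log_2\frac{2nB}{\gamma}\Big\rceil,\qquad
K=\Big\lceil4\ln\frac{200J^2nB}{\gamma}\Big\rceil .
\end{align}
We have not optimized the constants. Several ingredients have precedents. MISO \cite{MISO} stores a surrogate for each summand, and Osokin et al.\ \cite{Osokin} sample blocks in proportion to their duality gaps. Our use of continuous exponential weights, analyzed by shrinking the domain toward the comparator, follows \cite{Cover,HAK}.

\begin{algorithm}[t]
\caption{Epoch$(U,\ell_1,\dots,\ell_n)$}\label{alg:epoch}
\begin{algorithmic}[1]
\STATE form $\X'$, $P$ and $\Y$ by \eqref{eq:proj}; if $\X'$ has empty interior, return the $\ell_i$ unchanged
\STATE let $\mu_0$ be the uniform distribution on $\Y$
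\FOR{$t=0,\dots,T-1$}
\STATE let $y_t$ be the mean of $\mu_t$, and let $x_t=P^{-1}(y_t)$
\STATE apply the selection rule at $x_t$; if it succeeds, stop and report its point
\STATE take a cut at $(i,x_t)$ for the selected index $i$, and form $\phi_t$ by \eqref{eq:loss}
\STATE let $\mu_{t+1}\propto e^{-\phi_t}\mu_t$
\ENDFOR
\STATE \textbf{Refresh:} draw $t$ uniformly from $\{0,\dots,T-1\}$, and recall $x_t$, $\mu_t$ and the $p_i$ of that iteration
\STATE for each $i$ with $p_i>0$, take a new cut $g_i$ at $(i,x_t)$; if it is flat, replace $\ell_i$ by $(1-\theta_i)\ell_i+\theta_ig_i$
\STATE return $\ell_1,\dots,\ell_n$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{VR-CUT}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a point $x^0\in\X$
\STATE $\hat x=x^0$, $U_-=-nB$, $U_+=nB$
\FOR{$j=1,\dots,J$}
\STATE $U=(U_-+U_+)/2$; for each $i$, let $\ell_i$ be a cut at $(i,x^0)$
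\STATE run up to $K$ successive epochs at level $U$, stopping at the first success
\STATE if a point $z$ was reported, set $\hat x=z$ and $U_+=U+\gamma$; otherwise set $U_-=U-\gamma$
\ENDFOR
\STATE \textbf{Output:} $\hat x$
\end{algorithmic}
\end{algorithm}

The refresh takes convex combinations, so it preserves $-B\le\ell_i\le f_i$. The analysis rests on two lemmas. The first says that every sampled cut lowers the total weight by a fixed factor.

\begin{lemma}\label{lem:step}
Each $\mu_t$ is log-concave, and the loss \eqref{eq:loss} satisfies $\int e^{-\phi_t}\,d\mu_t\le e^{-\eta/2}$.
\end{lemma}

After $T$ iterations, even the point $P(x^*)$ must therefore have accumulated a large loss. The residuals at $x^*$ add up to at most $\Gamma(x^*)$, so steep cuts explain only a small part of this loss. The rest comes from flat cuts, and the refresh converts it into an increase of $\sum_i\ell_i(x^*)$.

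\begin{lemma}\label{lem:epoch}
Suppose that $F(x^*)\le U-\gamma$, and let $\Gamma^{\rm new}$ be the function $\Gamma$ after one epoch. Then
\[
\E\Big[\one\{\text{no success}\}\sqrt{\Gamma^{\rm new}(x^*)}\Big]\le\sqrt{\tfrac34\,\Gamma(x^*)} .
\]
\end{lemma}

\begin{theorem}\label{thm:main}
Let $L=\log(4nB/\gamma)$. With probability at least $9/10$, VR-CUT outputs $\hat x$ with $F(\hat x)\le F(x^*)+3\gamma$. It performs $O(L^2)$ refreshes, applies the selection rule $O(dL^3)$ times, and takes $O(nL^2+dL^3)$ cuts.
\end{theorem}

\section{Upper Bounds on Communication and Evaluations}\label{sec:upper}

In a broadcast protocol, a selection costs one rounded number per agent, and a cut costs $d+1$ rounded numbers. This gives our main result.

\begin{theorem}\label{thm:bits}
Let Assumption~\ref{asm} hold, let $\epsilon\in(0,1]$, and put $L=\log(2nd/\epsilon)$. There is a broadcast protocol that solves Problem~\eqref{prob} with $O((nd+d^2)L^4)$ bits. In total, the agents compute $O(nL^2+dL^3)$ subgradients and $O(ndL^3)$ function values.
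\end{theorem}

A cut can also be obtained from $O(d)$ evaluations by taking finite differences at a random nearby point, an idea of Lee, Sidford and Vempala \cite{LSV}.

\begin{theorem}\label{thm:values}
In the same setting, Problem~\eqref{prob} can be solved without subgradients by $O((nd+d^2)L^3)$ evaluations in expectation.
\end{theorem}

Together with stochastic gradient descent and Theorem~\ref{thm:lower}, these bounds determine both complexities when there are at least $d$ agents.

\begin{corollary}\label{cor:tight}
For $n\ge d$ and $0<\epsilon\le1/20$, the broadcast complexity and the evaluation complexity of Problem~\eqref{prob} on the unit ball are $\tilde\Theta(d\min\{n,\epsilon^{-2}\})$.
\end{corollary}

In this range, improving the accuracy from $n^{-1/2}$ to any inverse polynomial costs only logarithmic factors.

For submodular sums we apply VR-CUT to the Lov\'asz extensions. One value of an extension costs $d$ evaluations, so the basic selection rule would save nothing. We evaluate all summands on a single level set instead, which we sample with the help of the known function $\Gamma$.

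\begin{theorem}\label{thm:sfm}
The submodular problem can be solved with $O((nd+d^2)\log^3(2nM))$ evaluations.
\end{theorem}

By Theorem~\ref{thm:lower}(c), this is optimal up to logarithmic factors when $n\ge d$ and $M\ge d$.

\section{Conclusion}

Sampling agents against stored lower bounds gives a linear rate for every Lipschitz convex finite sum. It reduces the broadcast and evaluation costs from $\tO(nd^2)$ to $\tO(nd+d^2)$, which is nearly optimal at high accuracy for $n\ge d$.

Two questions are left open. Our protocol needs all agents to follow the iterates, so it does not improve the known bounds for point-to-point messages. Also, when a value costs as much as a subgradient, our bounds on the IFO complexity for $n\ge d$ leave a gap between $\tilde\Omega(nd^{1/3})$ and $\tO(nd)$.

\appendix

\section{The Proofs for Section~\ref{sec:lower}}

If $b$ is uniform on the unit sphere and $\|v\|\le1$, then
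\begin{align}\label{eq:subg}
\E e^{\lambda\ip vb}\le e^{\lambda^2/(2d)}\qquad\text{and}\qquad \Pr[|\ip vb|\ge s]\le2e^{-ds^2/2}.
\end{align}
For $b$ uniform on $\{\pm1\}^d$, we have $\E e^{\lambda\ip vb}\le e^{\lambda^2/2}$.

\subsection{The Proof of Theorem~\ref{thm:lower}}

\begin{proof}
We first assume that $\epsilon\le1/(10\sqrt n)$. Let $b_1,\dots,b_n$ be independent and uniform on the unit sphere. Put $f_i(x)=\ip{b_i}{x}$ and $b=\sum_ib_i$. Let $m_i$ be the conditional mean of $b_i$ given the seed and the final transcript, and let $m=\sum_im_i$.

Each step of the algorithm reveals information about a single $b_i$, whose index is determined by the past. Hence the $b_i$ stay conditionally independent, and each step changes at most one of their conditional means. These means are bounded martingales that start at zero, so they are orthogonal:
\begin{align}\label{eq:orth}
\E\|m\|^2=\sum_{i=1}^n\E\|m_i\|^2 .
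\end{align}
We have $\E\|b\|^2=n$ and $\E\|b\|^4\le3n^2$, so H\"older's inequality gives $\E\|b\|\ge\sqrt{n/3}$. A correct output satisfies $-\ip{b}{\hat x}\ge\|b\|-n\epsilon$, and every output satisfies $-\ip b{\hat x}\ge-\|b\|$. Therefore
\[
\E\|m\|\ge-\E\ip m{\hat x}=-\E\ip b{\hat x}\ge\tfrac13\sqrt{n/3}-n\epsilon,
\]
which gives $\E\|m\|^2\ge n/120$.

(a) Given the seed, the inputs that produce a given transcript form a product set $A_1\times\dots\times A_n$. By Jensen's inequality and \eqref{eq:subg}, $e^{\lambda\|m_i\|}\le e^{\lambda^2/(2d)}/\Pr[A_i]$ for every $\lambda>0$. Thus $\|m_i\|^2\le(2/d)\ln(1/\Pr[A_i])$. Summing over $i$ and averaging bounds \eqref{eq:orth} by $2/d$ times the entropy of the transcript given the seed. For a protocol of cost $C$ this entropy is at most $C\ln2$, so $C=\Omega(nd)$.

(b) The conditional law of $b_i$ is uniform on a section of the sphere, and $m_i$ is the projection of $b_i$ onto the span of the points at which $f_i$ was evaluated. An evaluation that raises the dimension of this span from $k$ to $k+1$ increases $\|m_i\|^2$ by at most $1/(d-k)$ in expectation. This is at most $2/d$ for $k\le d/2$. Let $Q_i$ be the number of evaluations of $f_i$. The increments with $k>d/2$ add up to at most $1$, and they occur only if $Q_i>d/2$. Hence $\E\|m_i\|^2\le4\E Q_i/d$, and $\sum_i\E Q_i\ge nd/480$.

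For general $\epsilon\le1/20$, let $n_0=\min\{n,\lfloor1/(400\epsilon^2)\rfloor\}$. Take an instance with $n_0$ functions, copy each of them $\lfloor n/n_0\rfloor$ times, and pad with zero functions. This multiplies the objective by a factor in $[1/2,1]$. An algorithm for the padded instance thus solves the original one, at the same cost, to accuracy $2\epsilon\le1/(10\sqrt{n_0})$. This gives $\Omega(n_0d)$ in (a) and (b).

(c) Let the $b_i$ be uniform on $\{\pm1\}^d$ and let $f_i(S)=\ip{b_i}{\one_S}$. An answer takes at most $2d+1$ values. After $Q$ evaluations, the argument for (a) gives $\E\|m\|^2\le2Q\ln(2d+1)$. For the output $S$, put $\zeta=\one_{[d]}-2\one_S$. Then $\ip\zeta b=\|b\|_1$ if $S$ is optimal, and $\ip\zeta b\ge-\|b\|_1$ always. Hence
\[
\sqrt{d\,\E\|m\|^2}\ge\E\ip\zeta b\ge\tfrac13\E\|b\|_1\ge\tfrac d3\sqrt{n/3},
\]
and $Q\ge nd/(54\ln(2d+1))$.
\end{proof}

\subsection{The Proof of Proposition~\ref{prop:ifo}}

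\begin{proof}
Let $u_1,\dots,u_m$ be independent uniform unit vectors, and let $j_1,\dots,j_m$ be uniformly random distinct indices. With $a=1/\sqrt{2m}$ and $\tau=a/(4m)$, define
\[
h_1(x)=a-\ip{u_1}{x},\qquad h_k(x)=\ip{u_{k-1}-u_k}{x}-\tau\quad(2\le k\le m).
\]
Let $f_{j_k}=(h_k)_+/2$, and let all other functions be zero.

By \eqref{eq:subg}, with probability at least $0.99$ we have $|\ip{u_k}{u_l}|\le1/(2m)$ for all $k\ne l$. The Gram matrix of the $u_k$ is then at least $I/2$, so the equations $\ip{u_k}x=a$ have a solution with $\|x\|^2\le2ma^2=1$. Thus $f(x^*)=0$. On the other hand, $|\ip{u_m}x|<\tau/2$ implies $\sum_kh_k(x)\ge3a/4$, and so $f(x)\ge3a/(8n)>\epsilon$.

Run an algorithm with $Q\le nm/16$ calls against the following modified oracle. It keeps a counter $k$, initially $0$. It answers truthfully for the indices $j_1,\dots,j_{k+1}$ and returns zero for all others. It increments $k$ whenever $j_{k+1}$ is queried. At counter $k$, the view of the algorithm is independent of $u_{k+1},\dots,u_m$. Hence, except with probability
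\[
2(Q+1)m\,e^{-d/(256m^3)}\le0.01,
\]
every query point and the output satisfy $|\ip{u_l}x|<\tau/2$ for all $l$ above the current counter. On this event $h_l(x)<0$ for $l\ge k+2$, so the modified oracle agrees with the true one.

When the counter reaches $k<m$, the index $j_{k+1}$ is uniform among at least $n/2$ candidates. With conditional probability at least $1/2$, finding it takes more than $n/4$ calls. To reach $m$ within $Q$ calls, fewer than $m/4$ of the searches can take this long. By Hoeffding's inequality, this has probability at most $e^{-m/8}<0.14$. The algorithm is therefore correct with probability at most $0.16$.
\end{proof}

\section{The Proofs for Section~\ref{sec:alg}}

We use the following facts from \cite[Section~5]{LV}. Linear images of log-concave distributions are log-concave. If a real random variable $Z$ is log-concave with mean $0$ and variance $1$, then its density is at most $1$, and
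\begin{align}\label{eq:lc}
\Pr[Z\ge0]\ge1/e,\qquad \Pr[|Z|>u]\le e^{1-u}\quad(u\ge0).
\end{align}

\subsection{The Proof of Lemma~\ref{lem:step}}

\begin{proof}
The losses are convex and $\Y$ is convex, so each $\mu_t$ is log-concave. Let $\sigma$ be the standard deviation of $a_i$ under $\mu_t$. The case $\sigma=0$ is immediate. Otherwise $a_i=1+\sigma Z$ with $Z$ as above.

Suppose that $\sigma\le288$. The tail bound in \eqref{eq:lc} gives $\E|Z|^k\le e\,k!$. For $0\le s\le1/2$ it follows that
\[
\E e^{-sZ}\le1+e\sum_{k\ge2}s^k\le e^{6s^2}.
\]
Taking $s=\eta\sigma$ and using $6\cdot288^2\,\eta\le1/2$, we obtain $\E e^{-\eta a_i}\le e^{-\eta+6\eta^2\sigma^2}\le e^{-\eta/2}$.

Suppose that $\sigma>288$. The density bound and \eqref{eq:lc} give $\Pr[Z\ge1/9]\ge1/e-1/9>1/4$. On this event $a_i\ge32$, so $\phi_t\ge4\eta$. Since $\phi_t\ge0$ everywhere,
\[
\E e^{-\phi_t}\le1-\tfrac14(1-e^{-4\eta})\le1-\eta/2\le e^{-\eta/2}.\qedhere
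\]
\end{proof}

\subsection{The Proof of Lemma~\ref{lem:epoch}}

\begin{proof}
Since $\Gamma(x^*)\ge U-F(x^*)\ge\gamma$, the set $\X'$ contains $x^*$ and has nonempty interior. Put $y^*=P(x^*)$.

For the analysis, we let the epoch continue after a success. A successful iteration uses the constant loss $\phi_t=\eta/2$, and the refresh is always performed. This changes nothing on the event of no success. Let $q$ be the probability that at least one iteration succeeds. We write $\E_t$ for expectation given the history before iteration $t$, and $q_t$ for the conditional probability that iteration $t$ succeeds. Then $\E q_t\le q$. Sums over cuts below range over the indices with $p_i>0$.

\emph{Step 1: the loss at $y^*$ is large.} By Lemma~\ref{lem:step}, every run satisfies
\[
\int e^{-\sum_t\phi_t}\,d\mu_0=\prod_{t=0}^{T-1}\int e^{-\phi_t}\,d\mu_t\le e^{-\eta T/2}.
\]
The set $(1-\alpha)y^*+\alpha\Y\subseteq\Y$ has $\mu_0$-measure $\alpha^d$. On this set, convexity gives $\phi_t\le\phi_t(y^*)+2\alpha\|\phi_t\|_\infty$, where the norm is taken over $\Y$. Hence
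\begin{align}\label{eq:regret}
\sum_t\phi_t(y^*)\ge\frac{\eta T}2-d\ln\frac1\alpha-2\alpha\sum_t\|\phi_t\|_\infty .
\end{align}
On $\X'$ we have $|r_i|\le2B$ and $\Gamma\ge\gamma/2$, so $\|\hat r_i\|_\infty\le4B/\gamma$. Since $p_ia_i=\theta_i\hat r_i$ and $\theta_i\le1$,
\[
\E_t\|\phi_t\|_\infty\le\eta\Big(\frac12+\frac{4nB}\gamma\Big)\le\frac{5\eta nB}{\gamma}.
\]
By \eqref{eq:params}, each of the two subtracted terms in \eqref{eq:regret} has expectation at most $\eta T/16$. Thus
\begin{align}\label{eq:large}
\frac1{\eta T}\sum_t\E\phi_t(y^*)\ge\frac38 .
\end{align}

\emph{Step 2: steep cuts contribute little.} The randomness of the cut rule is independent of the selection. We may therefore imagine that a cut is drawn for every $i$ before the index is selected. Using $p_ia_i=\theta_i\hat r_i$ again,
\begin{align}\label{eq:split}
\frac{\E_t\phi_t(y^*)}\eta=\E_t\sum_{i\text{ flat}}\theta_i\hat r_i(y^*)+\frac18\,\E_t\sum_{i\text{ steep}}\theta_i\big(\hat r_i(y^*)\big)_++\frac{q_t}2 .
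\end{align}
Both $g_i$ and $\ell_i$ lie below $f_i$, so $(r_i(x^*))_+\le f_i(x^*)-\ell_i(x^*)$. The sum over steep cuts is therefore at most
\[
\frac{F(x^*)-\sum_{i=1}^n\ell_i(x^*)}{U-\sum_{i=1}^n\ell_i(x^*)}\le1 .
\]

\emph{Step 3: flat cuts measure the progress.} A refresh at iteration $t$ adds $\sum_{i\text{ flat}}\theta_ir_i$ to $\sum_i\ell_i$. Consequently
\[
1-\frac{\Gamma^{\rm new}(x^*)}{\Gamma(x^*)}=\sum_{i\text{ flat}}\theta_i\hat r_i(y^*).
\]
The refresh index is uniform and independent of the run, and the new cuts have the same conditional law as those in \eqref{eq:split}. Averaging \eqref{eq:split} over $t$ and applying \eqref{eq:large}, we get
\[
\E\,\frac{\Gamma^{\rm new}(x^*)}{\Gamma(x^*)}\le1-\frac38+\frac18+\frac q2=\frac34+\frac q2 .
\]
The new functions are still lower bounds, so $\Gamma^{\rm new}(x^*)\ge\gamma>0$. The Cauchy--Schwarz inequality now gives
\[
\E\Bigg[\one\{\text{no success}\}\sqrt{\frac{\Gamma^{\rm new}(x^*)}{\Gamma(x^*)}}\Bigg]\le\sqrt{(1-q)\Big(\frac34+\frac q2\Big)}\le\sqrt{\frac34}.\qedhere
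\]
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}

\begin{proof}
Each bisection step replaces the width $w=U_+-U_-$ by $w/2+\gamma$. Initially $w=2nB\ge2\gamma$. Hence the intervals are nested, $|U|\le nB$ throughout, and the final width is at most $2\gamma+2^{-J}\cdot2nB\le3\gamma$.

Consider a level with $F(x^*)\le U-\gamma$. At its start $\Gamma(x^*)\le2nB$, and at all times $\Gamma(x^*)\ge\gamma$. Applying Lemma~\ref{lem:epoch} to the $K$ epochs in turn gives
\[
\Pr[\text{no success at this level}]\le(3/4)^{K/2}\sqrt{2nB/\gamma}\le\frac1{10J}.
\]
So with probability at least $9/10$, every such level ends in a success. On this event $U_-\le F(x^*)$ throughout. We always have $F(\hat x)\le U_+$, which proves the accuracy claim.

There are at most $JK=O(L^2)$ epochs. Each uses at most $T=O(dL)$ selections and $T+n$ cuts. The initializations use $nJ$ further cuts.
\end{proof}

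\section{The Proofs for Section~\ref{sec:upper}}

Under Assumption~\ref{asm}, we fix $x^0\in\X$ and subtract $f_i(x^0)$ from $f_i$, so that $|f_i|\le2$ on the unit ball. We take
\[
B=7,\qquad \gamma=\epsilon/3,\qquad \delta=\gamma/(2n).
\]
Call a cut at $(i,x)$ \emph{accurate} if $g_i(x)\ge f_i(x)-\delta$. We use the following selection rule with accurate cuts.

For each $i$, compute a multiple $v_i$ of $\delta$ with $f_i(x)-2\delta\le v_i\le f_i(x)-\delta$. If $\sum_iv_i\le U$, succeed with $z=x$, which is valid because $F(x)\le U+2n\delta=U+\gamma$. Otherwise, return $i$ with probability proportional to $w_i=(v_i-\ell_i(x))_+$. In this case $\sum_iw_i>\Gamma(x)$. Whenever $p_i>0$, we therefore have
\[
p_i\Gamma(x)\le w_i=v_i-\ell_i(x)\le g_i(x)-\ell_i(x),
\]
which is \eqref{eq:compat}. Theorem~\ref{thm:main} then gives $f(\hat x)-f(x^*)\le3\gamma/n\le\epsilon$ with probability at least $9/10$. It remains to construct accurate cuts and to count the costs.

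\subsection{The Proof of Theorem~\ref{thm:bits}}

\begin{proof}
To produce a cut at $x$, agent $i$ forms a tangent $x'\mapsto\ip s{x'}+c$ of $f_i$ at $x$, where $\|s\|\le1$ and $|c|\le3$. It rounds each coordinate of $s$ toward zero to a multiple of $\delta/(4d)$. This changes the function by at most $\delta/4$ on the unit ball. It then replaces $c$ by a multiple of $\delta/4$ in $[c-\delta/2,c-\delta/4]$. On the ball, the result lies below the tangent and within $\delta$ of it. It is thus an accurate cut, and it can be posted with $O(dL)$ bits.

For a selection, the agents post $v_1,\dots,v_n$, which takes $O(nL)$ bits. All other objects in the algorithm, including $\ell_i$, $\mu_t$, $x_t$, $p_i$ and $\theta_i$, are functions of the transcript and the shared seed. Every agent can determine them without communication. By Theorem~\ref{thm:main}, the cost is
\[
O(dL^3)\cdot O(nL)+O(nL^2+dL^3)\cdot O(dL)=O((nd+d^2)L^4).
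\]
A cut uses one subgradient and one value, and a selection uses $n$ values. This gives the oracle counts.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:values}}

\begin{proof}
Let $\rho=\delta/(4\sqrt d)$, $\omega=\delta/8$ and $h=\rho\omega/(2d)$. To produce a cut at $(i,x)$, draw $z$ uniformly from $x+[-\rho,\rho]^d$, so that $\|z-x\|\le\delta/4$. With $2d+1$ evaluations, compute
\[
s_j^+(z)=\frac{f_i(z+he_j)-f_i(z)}h,\qquad s_j^-(z)=s_j^+(z-he_j)\qquad(j\in[d]),
\]
where $e_j$ is the $j$-th coordinate vector. By convexity, every subgradient $s$ of $f_i$ at $z$ satisfies $s_j^-\le s_j\le s_j^+$. When $s_j^+-s_j^-$ is integrated over $z_j$, only two boundary intervals of length $h$ remain. Since $|s_j^+|\le1$, we get $\E[s_j^+-s_j^-]\le h/\rho$. By Markov's inequality, the test
\[
\sum_{j=1}^d(s_j^+-s_j^-)\le\omega
\]
is passed with probability at least $1/2$. We redraw $z$ until it is passed. Then $\|s^+-s\|\le\omega$, and we return
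\[
g_i(x')=f_i(z)+\ip{s^+}{x'-z}-3\omega .
\]
For $x'\in\X$ we have $\|x'-z\|\le3$. So $g_i$ lies below the tangent $f_i(z)+\ip s{x'-z}$ and within $6\omega$ of it. In particular $-7\le g_i\le f_i$ on $\X$. Moreover,
\[
g_i(x)\ge f_i(x)-2\|z-x\|-4\omega\ge f_i(x)-\delta .
\]
Thus the cut is always accurate, and it costs $O(d)$ evaluations in expectation. A selection costs $n$ evaluations, and the claim follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{The Proof of Corollary~\ref{cor:tight}}

\begin{proof}
Theorem~\ref{thm:lower} gives the lower bounds. For $n\ge d$, Theorems~\ref{thm:bits} and~\ref{thm:values} give the upper bound $\tO(nd)$.

For the upper bound $\tO(d/\epsilon^2)$, run $N$ steps of projected gradient descent with step size $1/\sqrt N$. Step $t$ uses the slope $s_t$ of an accurate cut at $(i_t,x_t)$, where $i_t$ is uniform. Both constructions above give $\|s_t\|\le2$, and
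\[
f_{i_t}(x_t)-f_{i_t}(x^*)\le\ip{s_t}{x_t-x^*}+\delta .
\]
Telescoping $\|x_t-x^*\|^2$ gives $\sum_t\ip{s_t}{x_t-x^*}\le4\sqrt N$. The average iterate therefore has expected error at most $4/\sqrt N+\delta$. This is at most $\epsilon/3$ for $N=\lceil(24/\epsilon)^2\rceil$, and Markov's inequality gives success probability $2/3$. Each step costs $O(dL)$ bits, or $O(d)$ evaluations in expectation.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:sfm}}

\begin{proof}
Let $\X=[0,1]^d$. Sorting the coordinates of $x\in\X$ gives a chain $\emptyset=S_0\subset\dots\subset S_d=[d]$ and a convex combination $x=\sum_k\lambda_k\one_{S_k}$. The Lov\'asz extension is $f_i(x)=\sum_k\lambda_kf_i(S_k)$. It is continuous and convex. The linear function $g_i$ determined by $g_i(\one_{S_k})=f_i(S_k)$ for all $k$ satisfies $g_i\le f_i$ on $\X$ and $g_i(x)=f_i(x)$ \cite{Lovasz}. For $x'\in\X$ we also have
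\[
g_i(x')=f_i([d])-g_i(\one_{[d]}-x')\ge-2M.
\]
Hence $g_i$ is a cut with $B=2M$, and it costs $d$ evaluations.

For the selection rule at $x$, let $Z=\sum_k\lambda_k\big(\Gamma(\one_{S_k})\big)_+$. Since $\Gamma$ is affine, $Z\ge\Gamma(x)>0$. Draw $k$ with probability $\lambda_k(\Gamma(\one_{S_k}))_+/Z$, and evaluate all $n$ functions at $S_k$. If $F(S_k)\le U$, succeed with $z=\one_{S_k}$. Otherwise, return $i$ with probability proportional to $f_i(S_k)-\ell_i(\one_{S_k})$. These numbers are nonnegative, and their sum exceeds $\Gamma(\one_{S_k})>0$. Therefore
\[
p_i\le\frac1Z\sum_k\lambda_k\big(f_i(S_k)-\ell_i(\one_{S_k})\big)\le\frac{g_i(x)-\ell_i(x)}{\Gamma(x)},
\]
which is \eqref{eq:compat}. At a refresh, we evaluate every $f_i$ on the whole chain. These $nd$ evaluations determine all the cuts and all the $p_i$.

Run VR-CUT with $x^0=0$ and $\gamma=1/4$. Its output is the indicator vector of a set. With probability at least $9/10$, its value is within $3/4$ of the minimum, so it is optimal by integrality. With $L=\log(32nM)$, the number of evaluations is
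\[
n\cdot O(dL^3)+d\cdot O(nL^2+dL^3)+nd\cdot O(L^2)=O((nd+d^2)\log^3(2nM)).\qedhere
\]
\end{proof}

\end{document}
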